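# Breaking the √n Barrier for Disjoint Paths in Undirected Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time algorithm that routes $\Omega(\mathrm{OPT}^{\delta})$ demand pairs on node-disjoint paths in any undirected graph, for an absolute constant $\delta>0$. It yields $O(n^{1/2-\varepsilon})$-approximations for Maximum Node-Disjoint Paths and Maximum Edge-Disjoint Paths, with no congestion. The best previous ratio for both problems in general graphs was $O(\sqrt n)$.

## 1. Introduction

An instance of Maximum Node-Disjoint Paths (NDP) is a simple undirected $n$-vertex graph $G$ with a collection of *demand pairs* $(s,x)$. We call $s$ the source, $x$ the sink, and both *terminals*. Pairs may share terminals, and $s=x$ is allowed. A *demand path* joins the terminals of a pair. The goal is to route as many pairs as possible on vertex-disjoint paths, and $\mathrm{OPT}$ denotes the optimum. In Maximum Edge-Disjoint Paths (EDP) the paths need only be edge-disjoint.

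**Previous results.** The best known ratio in general graphs is $O(\sqrt n)$, due to Kolliopoulos and Stein [19] for NDP and to Chekuri, Khanna and Shepherd [3] for EDP. The flow relaxation has integrality gap $\Omega(\sqrt n)$, even in planar graphs.

For planar NDP, Chuzhoy, Kim and Li [6] obtained ratio $\tilde O(n^{9/19})$ and routed $\mathrm{OPT}^{1/19}/\mathrm{polylog}\,n$ pairs. EDP with congestion 2 has a polylogarithmic approximation [8]. Without congestion, both problems are hard to approximate within $2^{\log^{1-\gamma}n}$ for every $\gamma>0$, under a standard assumption [7]. In directed graphs, ratio $n^{1/2-\gamma}$ is NP-hard [16].

Lampis and Vasilakis [20] studied parameterized approximation of NDP. They gave an approximation scheme for tree-depth and ruled one out for pathwidth. Exact NDP is W[1]-hard when parameterized by the number of routed pairs [21].

**New results.**

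**Theorem 1.** *There are a constant $c$ and an algorithm with expected polynomial running time that, given an NDP instance and an integer $t\ge1$, routes $t$ pairs whenever $\mathrm{OPT}\ge(2t)^c$. Hence $\Omega(\mathrm{OPT}^{\delta})$ pairs can be routed, where $\delta=1/c$.*

**Theorem 2.** *For some constant $\varepsilon>0$, randomized polynomial-time algorithms achieve the following ratios:*

- *(a) $O(n^{1/2-\varepsilon})$ for NDP;*
- *(b) $O(n^{1/2-\varepsilon})$ for EDP;*
- *(c) $O(\mathrm{tw}^{1-\varepsilon})$ for NDP, where $\mathrm{tw}$ is the treewidth.*

The constants $\delta$ and $\varepsilon$ are very small, and we do not optimize them.

**Outline.** We first reduce to instances in which every demand path is highly connected to one wall (§3). The structure theorem of Gorsky, Seweryn and Wiederrecht [14] then reduces the problem to graphs almost embedded in a surface (§4). There, a flat piece of the wall can join any non-crossing pairs of paths that reach it (§5). Three cases remain.

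1. Many paths reverse orientation. They can be used to undo crossings (§6).
2. Many sinks are far apart. Other paths can be led around them (§7).
3. The terminals of an optimal solution form two clusters. A rank argument for the intersection form of the surface identifies a pattern that occurs in the optimum and that guarantees a routing wherever it occurs (§8).

The distinction between spread and clustered terminals follows the planar algorithm of [6].

## 2. Preliminaries

"Disjoint" means vertex-disjoint. To *link* $X$ to $Y$ is to find $|X|$ disjoint paths from $X$ to $Y$. We write $\partial C$ for the set of neighbours of $C$ outside $C$.

### 2.1 Walls and rank

A wall $W$ of order $w$ is a subdivided hexagonal grid with $w$ disjoint rows and $w$ disjoint columns. For $|Z|<w$, all rows and columns missing $Z$ lie in one component of $G-Z$, denoted $\mathrm{big}(Z)$. Call $Z$ a *cut for* $X$ if $X\cap\mathrm{big}(Z)=\emptyset$.

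Put $\kappa=\lfloor w/3\rfloor$. The *rank* $\rho(X)$ is the minimum size of a cut for $X$, capped at $\kappa$. This is the matroid of the tangle of $W$ [24]. It can be computed by one minimum cut computation per row. Independence and closure ($\mathrm{cl}$) refer to this matroid. A family of pairs is *independent* if its terminals are distinct and form an independent set.

An instance with a wall is **$N$-focused** if $\kappa\ge N$ and every demand path has rank at least $N$.

**Lemma 3.** *If $\rho(X)<N\le\kappa$, then $X$ meets at most $\rho(X)$ members of any family of disjoint paths of rank at least $N$.*

*Proof.* Let $Z$ be a minimum cut for $X$. Each path meets $\mathrm{big}(Z)$, so if it meets $X$ it meets $Z$. ∎

**Lemma 4.** *In an $N$-focused instance, let $J$ be independent with $|J|+2\le N$. If $(s,x)$ is a demand pair and $s,x\notin\mathrm{cl}(J)$, then $\rho(J\cup\{s,x\})=|J|+2$.*

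*Consequently, if a set of pairs contains $2i\le N$ simultaneously routable pairs, greedy selection finds $i$ independent pairs in it.*

*Proof.* Otherwise $J\cup\{s,x\}$ has a cut $Z$ of size $|J|+1$. Let $C$ be the component of $G-\mathrm{big}(Z)$ containing $s$, and let $C'$ be the union of the other components. Then $x\in C'$, since no demand path has rank below $N$. The sets $Z\cap C$ and $Z\cap C'$ are cuts for $C$ and $C'$. Hence $|Z\cap C|\ge|J\cap C|+1$ and $|Z\cap C'|\ge|J\cap C'|+1$, a contradiction.

The last statement follows by applying Lemma 3 to $\mathrm{cl}(J)$. ∎

**Lemma 5.** *Given $U\subseteq V(G)$ and $1\le\mu<\kappa$, we can partition $U$ into connected parts of rank at most $\mu$ with the following property. After the parts are contracted, the ends of any path in $G[U]$ of rank at most $\mu$ are at distance at most $2\mu$.*

*Proof.* Start with singletons, and merge adjacent parts while their union has rank at most $\mu$.

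Let $Z$ be a minimum cut for such a path $P$. At most $\mu$ parts meet $Z$. A part that meets $P$ and misses $Z$ lies outside $\mathrm{big}(Z)$. No two such parts are adjacent, since they would have been merged. So a simple path through the parts meeting $P$ visits at most $2\mu+1$ parts. ∎

Two pairs of distinct points on a line are *in series*, *nested*, or *crossing*. A family of pairs is *homogeneous* if every two members are in the same relation.

**Lemma 6.** *Among $r^3$ pairs with distinct ends, we can find $r$ that form a homogeneous family.*

*Proof.* Sort by left ends. By the Erdős–Szekeres theorem, the right ends contain a decreasing subsequence of length $r$ or an increasing one of length $r^2$. The former is nested. The interval graph of the latter has a clique or a stable set of size $r$. ∎

### 2.2 Results we use

A graph is **$p$-almost embedded** if it is an edge-disjoint union of a graph $H$ and at most $p$ pairwise disjoint *vortices*, as follows.

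- $H$ is drawn in a closed connected surface $\Sigma$ of Euler genus at most $p$.
- Each vortex has its own closed disc in $\Sigma$, and these discs are disjoint. The disc meets the drawing exactly in the vertices $v_1,\dots,v_l$ that the vortex shares with $H$. They lie on its boundary in this order.
- The vortex has a path decomposition $X_1,\dots,X_l$ with $v_j\in X_j$ and $|X_j|\le p$.

To pass to an induced subgraph, we keep the deleted vertices as isolated vertices.

**(T1) Finding walls** [2, 11]. There is a polynomial $\theta$ such that, in expected polynomial time, one can find either a wall of order $w$ or a tree decomposition with bags of size at most $\theta(w)/10$.

**(T2) Routing through a clique minor** [25, (5.3)], [15, Lemma 6.3]. There is a polynomial $h$ with the following property. Suppose we have $t$ pairs with distinct terminals and a $K_{h(t)}$-model. Suppose no separation $(A,B)$ of order below $2t$ has all terminals in $A$ and a branch set in $B\setminus A$. Then the pairs can be routed in polynomial time.

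**(T3) The local structure theorem** [14, Theorem 15.1]. Given $h$, $r$ and a wall of order at least $\mathrm{poly}(h,r)$, one can find one of the following in time $\mathrm{poly}(h,r,n)$.

1. A $K_h$-model controlled by the wall: for $|Z|<h$, every branch set missing $Z$ lies in $\mathrm{big}(Z)$.
2. A set $A$, a rendition of $G-A$ in a surface with pairwise disjoint vortices, and a subwall of order $r$ in $G-A$ that is flat in the rendition. In particular, no cycle of the subwall lies in a single cell. The size of $A$, the Euler genus, and the number and depth of the vortices are at most $\mathrm{poly}(h)$, independently of $r$.

A *rendition* splits a graph into edge-disjoint subgraphs, called cells, each assigned a closed disc. The discs meet only in finitely many boundary points, called nodes. Nodes are vertices, and a cell shares only its nodes with other cells. Cells with more than three nodes are vortices. A vortex of depth $d$ with nodes $v_1,\dots,v_l$ has a path decomposition with $v_j\in X_j$ and $|X_j\cap X_{j+1}|=O(d)$, computable in polynomial time [23, 14].

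**(T4) Sparsity** [17, 26]. A $p$-almost embedded graph has no clique minor of order above $O(p^{3/2})$. Hence, for some $D=O(p^2)$, all its minors are $(D-1)$-degenerate.

**(T5) Odd paths** [4, 5]. Suppose edges have signs in $\mathbb Z_2$, and call a path *odd* if its signs sum to 1. Given a vertex set $\Omega$ and an integer $b$, one can find in polynomial time either $b$ disjoint odd $\Omega$-paths or at most $2b$ vertices meeting all odd $\Omega$-paths. An $\Omega$-path meets $\Omega$ exactly in its two distinct ends.

**(T6) The intersection form.** On a surface of Euler genus $g$, the mod 2 intersection number $\langle\cdot,\cdot\rangle$ is a symmetric bilinear form of rank at most $g$ on the cycle space of any drawn graph. It has the following standard properties.

- Disjoint closed walks have product 0.
- $\langle\gamma,\gamma\rangle=1$ exactly when $\gamma$ reverses orientation.
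- Suppose two closed curves are disjoint outside a disc and each traverses the disc once. Their product is 1 exactly when their ends alternate on its boundary.

## 3. Reduction to focused instances

**Lemma 7.** *Given $Y\subseteq V(G)$ with $|Y|=\theta(w)$, we can find in expected polynomial time either*

- *a separation $(A,B)$ with $|A\cap B|<\min(|Y\cap A|,|Y\cap B|)$, or*
- *a wall of order $w$ for which $\rho(Y)=\kappa$.*

*Proof.* We maintain a subgraph $G'$, initially $G$. For all $Y_1,Y_2\subseteq Y$, it has as many disjoint $Y_1$–$Y_2$ paths as $G$. Apply (T1) to $G'$.

A tree decomposition gives a separation of order at most $|Y|/10$ with at least $|Y|/3$ vertices of $Y$ on each side. By the invariant and Menger's theorem, we can find such a separation in $G$. If we obtain a wall and $\rho(Y)=\kappa$ in $G'$, the same holds in $G$.

Otherwise work in $G'$. Let $Z$ be a minimum cut for $Y$, and choose $v$ with $\rho(Y\cup\{v\})>|Z|$. Then $v\in\mathrm{big}(Z)$. We show that deleting $v$ preserves the invariant, so that we can repeat.

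Let $G_0=G'[\mathrm{big}(Z)\cup Z]$. A family of disjoint $Y_1$–$Y_2$ paths intersects $G_0$ in disjoint, possibly trivial, paths from some $Z_1\subseteq Z$ onto some $Z_2\subseteq Z$. Substituting any other linkage from $Z_1$ onto $Z_2$ in $G_0$ gives a flow of the same value that respects unit vertex capacities.

Suppose $G_0-v$ has no such linkage. Then $G_0$ has a separation $(A,B)$ with $Z_1\subseteq A$ and $Z_2\subseteq B$ whose separator $S$ contains $v$ and has size at most $|Z_1|$. By symmetry, assume $\mathrm{big}(Z\cup S)\subseteq B\setminus A$. All neighbours of this component lie in $(Z\setminus Z_1)\cup S$. That set is therefore a cut for $Y\cup\{v\}$ of size at most $|Z|$, a contradiction. ∎

**Proposition 8.** *Suppose an algorithm routes $t$ pairs in every $N$-focused induced subinstance of $G$ with optimum at least $K$. Then, with polynomially many calls to it, we can route $t$ pairs in $G$ whenever $\mathrm{OPT}\ge t(K+\mathrm{poly}(N))$.*

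*Proof.* Put $j=(2N+1)N$, $w=3(2j+1)$ and $\theta=\theta(w)$. We find either $t$ disjoint demand paths or one demand path that meets at most $K+2\theta$ paths of an optimal solution. In the latter case we keep that path, delete its vertices, and repeat.

Maintain a connected set $C$ that contains a demand pair and whose neighbourhood $Y=\partial C$ has size at most $\theta$. Initially $C$ is a component of $G$. If $|Y|=\theta$, apply Lemma 7 to $G[C\cup Y]$.

*Case 1: $|Y|<\theta$, or the lemma returns a separation.* Let $Z$ be a single vertex of $C$ in the first situation and the separator in the second. Every component of $G[C]-Z$ has at most $\theta$ neighbours, and fewer than $\theta$ in the second situation. In both situations it is a proper subset of $C$.

If some component contains a demand pair, replace $C$ by it. Otherwise every demand path meeting $C$ meets $Y\cup Z$, and we return any demand path in $C$.

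*Case 2: the lemma returns a wall with $\rho(Y)=2j+1$.* Apply Lemma 5 to all of $G[C\cup Y]$ with $\mu=N$.

Suppose no demand pair is at contracted distance at most $2N$. Then this subinstance is $N$-focused, and we call the given algorithm. If it fails, fewer than $K$ optimal paths lie in $C$. We then return any demand path in $C$.

Otherwise we find a demand path $P$ of rank at most $j$. Let $Z$ be a minimum cut for $P$. Since $|Y\cap\mathrm{big}(Z)|\ge\rho(Y)-|Z|>|Z|$, the set $Z'=Z\cup(Y\setminus\mathrm{big}(Z))$ has size below $\theta$. The set $C'=C\setminus(\mathrm{big}(Z)\cup Z)$ satisfies $\partial C'\subseteq Z'$ and $V(P)\subseteq C'\cup Z'$.

If a component of $G[C']$ contains a demand pair, replace $C$ by it. It is a proper subset of $C$, since it has fewer than $\theta$ neighbours. Otherwise every demand path meeting $P$ meets $Z'$, and we return $P$. ∎

## 4. Reduction to almost embedded graphs

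Sections 5–8 prove the following.

**Proposition 9.** *There are $K,N_0\le\mathrm{poly}(p,t)$ such that $t$ pairs can be routed in polynomial time in every $N_0$-focused, $p$-almost embedded instance with $\mathrm{OPT}\ge K$.*

*Proof of Theorem 1.* By Proposition 8, it suffices to treat $N$-focused instances in which $N$ and $\mathrm{OPT}$ exceed suitable polynomials in $t$. Apply (T3) with $h=\max(h(t),2t,5)$.

If it returns a clique model, choose $t$ independent pairs by Lemma 4. Since the model is controlled by the wall, the hypothesis of (T2) holds and we route them.

Otherwise let $V^*$ consist of the nodes of the rendition and the sets $X_j\cap X_{j+1}$ of its vortices. In this proof, neighbourhoods are taken in $G-A$. Form $G^*$ from $G[V^*]$ by making $\partial C$ a clique for every component $C$ of $G-A-V^*$. Each such $C$ lies in one non-vortex cell or one vortex bag. So $G^*$ is $p$-almost embedded for some $p=\mathrm{poly}(t)$ with $p\ge|A|$.

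Take $r=2p+2$ in (T3). For a component $C$, put $Z=A\cup\partial C$, so that $|Z|\le2p$. Two rows and two columns of the flat subwall miss $Z$. They contain a cycle, which cannot lie in $C$. These rows and columns can be taken from rows and columns of $W$ that miss $Z$, so $C\ne\mathrm{big}(Z)$. Hence $\rho(C)\le2p<N$, and $C$ contains no demand path.

For a terminal $z\notin A$, put $\Gamma(z)=\{z\}$ if $z\in V^*$, and $\Gamma(z)=\partial C$ if $z$ lies in the component $C$. For every demand pair $(s,x)$ avoiding $A$, give $G^*$ all demands in $\Gamma(s)\times\Gamma(x)$. Every optimal path avoiding $A$ projects to a demand path of $G^*$, so the new optimum is at least $\mathrm{OPT}-p$.

By Propositions 8 and 9, we can route $Dt$ pairs in $G^*$. By (T4), $t$ of these paths are pairwise non-adjacent in $G^*$. Add to each of them all components $C$ that have a neighbour on it. The resulting vertex sets are connected in $G$, and each contains an original demand pair. They are disjoint because each $\partial C$ is a clique of $G^*$. ∎

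## 5. Setting up the almost embedded case

Fix an instance as in Proposition 9, and fix $K$ disjoint demand paths, which we call the *optimal paths*. They are used only in the analysis. All of the following parameters are polynomial in $p$ and $t$.

| Used in | Parameters |
|---|---|
| §6 | $b=\big(2(3t)^3+t(6t+1)+Dp+1\big)^3$ |
| §7 | $k=4t(t+1)$, $\;a=3k^3$, $\;q=2a^5$, $\;m=aD^2(2a+2p+1)(2q+a+1)$ |
| distances | $\mu=(aD+1)m$, $\;R=10\mu$, $\;\omega=(2R+7)\mu$ |
| §8 | $D'=4D+2\omega+1$, $\;\nu=3b+D'(t+p+5)^3$, $\;L=4\nu^2$ |
| throughout | $K=3\big(6aD+(3aD+p)^2(3b+2D'L^3)\big)$, $\;N=10K$ |

We take $N_0\ge N$ large enough for Lemma 10 to give a flat subwall of order $20N$.

### 5.1 Shadows and distances

For each vortex, draw the path $v_1v_2\cdots v_l$ along the boundary of its disc. Call it the *rim*. Let $\hat H$ be $H$ together with the rims. Rim edges need not be edges of $G$.

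The *shadow* of a vortex vertex $v$ is the rim subpath on $\{v_j:v\in X_j\}$. Any other vertex is its own shadow. The shadow of a subgraph consists of the shadows of its vertices and its edges in $H$. Connected subgraphs have connected shadows.

Making every vortex bag a clique preserves the almost embedding. So (T4) gives:

**(S)** For any family of disjoint connected subgraphs, the intersection graph of their shadows is $(D-1)$-degenerate, and hence $D$-colourable.

Fix a vertex $\hat v$ in the shadow of each $v$, with $\hat v=v$ when $v\in V(H)$.

Obtain a connected drawn graph $T$ from $\hat H$ by adding a vertex in each face, adjacent to all vertices incident with that face. The *content* of a subgraph of $T$ consists of its non-vortex vertices of $G$ and the bags $X_j$ of its rim vertices $v_j$. The shadow of a path meets a subgraph of $T$ exactly when the path meets its content.

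Partition the non-vortex vertices by Lemma 5. Let every other vertex of $T$ be a part by itself. The content of each part has rank at most $\mu$. From now on, **distance** means distance in $T$ with the parts contracted, with $v$ represented by $\hat v$. Vertices of one rim are within distance 2 of each other. Lemma 5, applied up to the first vortex vertex of a path, gives:

**(N)** Suppose $x$ is at distance more than $2\mu+1$ from all rims. Then a connected subgraph of rank at most $\mu$ containing $x$ has no vortex vertex and lies within distance $2\mu$ of $x$.

### 5.2 The router

Call a subwall *flat* if it is drawn in the standard way in a closed disc that contains no vortex vertex.

**Lemma 10.** *In a wall of order at least $\mathrm{poly}(p,r)$, we can find a flat subwall of order $r$.*

*Proof.* We first find a large subwall with no vortex vertex. Split the wall into an $\ell\times\ell$ array of subwalls, and suppose each contains a vortex vertex. Then there is an $\ell\times\ell$ grid model with a vortex vertex in every branch set.

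Within each branch set, contract the non-vortex vertices onto vortex vertices along a forest in $H$. Delete all other non-vortex vertices. The result is $p$-almost embedded, has only vortex vertices, and retains the grid minor.

To its drawn part, add the rims and one hub per vortex, adjacent to that rim. Each component has radius $O(p)$, so the treewidth is $O(p^2)$ [10, 9]. Replacing each $v_j$ by $X_j$ gives a tree decomposition of the contracted graph of width $O(p^3)$. Thus $\ell=O(p^3)$. Taking $\ell$ larger gives a subwall in $H$ with no vortex vertex. Let $w$ be its order.

Consider the drawing of this subwall alone, viewed as an unsubdivided hexagonal wall with $B$ bricks. By Euler's formula it has at least $B+1-p$ disc faces. Their total length is at most $6B+O(w)$. Each has length at least 6, with equality only for a brick, and no brick bounds two faces.

Hence all but $O(w+p)$ bricks bound disc faces. At most $p$ of these faces contain a vortex disc. If $w$ is a large multiple of $r^2+p$, some subwall of order $r$ has no exceptional brick. Its faces form the required disc. ∎

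In a flat subwall of order $20N$, choose three disjoint subwalls of order $5N+2$. In each, let $C_0,\dots,C_{2N}$ be the perimeters of the concentric subwalls of orders $N+2,N+4,\dots,5N+2$. The closed disc bounded by $C_N$ is its *collar*.

A path of $T$ between two collars meets the cycles $C_{N+1},\dots,C_{2N}$ of the first. For $|Z|<N$, one of these cycles lies in $\mathrm{big}(Z)$. So the content of the path has rank at least $N>(6R+1)\mu$. It follows that no vertex is within distance $3R$ of two collars.

For one of the three choices, therefore, at least $K/3$ optimal pairs have both terminals at distance more than $3R$ from the collar. The algorithm tries all three. Fix this choice and **discard all demand pairs with a terminal within distance $3R$ of the collar.**

The closed disc $\Delta$ bounded by $C_0$ is the *router*. Its *ports* are the $N$ vertices where its inner columns enter from above. They form a set $\Omega$, ordered from left to right.

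Any non-crossing matching of ports can be realized by disjoint paths in $\Delta$: join ports $i<j$ using their columns and the row at depth $j-i$. A *rainbow* matches two equally large sets of ports, lying in disjoint intervals, in reverse order.

Let $G^-$ be obtained by deleting all vertices in $\Delta$ and restoring each port with only its upward column edge. Ports have degree one in $G^-$.

If $|Z|<N$, then $Z$ misses a column of $W$ through a port, and it misses one of $C_1,\dots,C_N$. Call that cycle $C_Z$. Thus:

**(C)** $C_Z$ lies in $\mathrm{big}(Z)$ and is joined to a port by a path of $G^-$ inside $\mathrm{big}(Z)$. Every path from outside the collar meets $C_Z$ before it meets $\Delta$.

So every path from outside the collar to a port has rank at least $N$. Also, by Menger's theorem, every independent set of at most $N$ vertices outside the collar can be linked to $\Omega$ in $G^-$.

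We need one standard rerouting argument.

**Lemma 11.** *In a subgraph of $G^-$, let $\mathcal Q$ be a family of disjoint paths, each with an end in $\Omega$. If $X$ can be linked to $\Omega$, we can find such a linkage that meets at most $|X|$ members of $\mathcal Q$.*

*Proof.* Use minimum-cost flow to minimize the number of edges outside $\bigcup\mathcal Q$. Suppose the linkage meets $Q\in\mathcal Q$ but uses no port of $Q$. Follow $Q$ from a port to its first vertex on the linkage, and divert that linkage path along $Q$. This lowers the cost. So every member that is met contains one of the $|X|$ ends in $\Omega$. ∎

## 6. Paths that reverse orientation

Choose local orientations at the vertices of $T$ that agree throughout the collar and along each rim. Give an edge sign $\lambda=1$ if the orientations at its ends disagree along it, and sign 0 otherwise. Vortex edges get sign 0.

A $u$–$v$ walk in $G$ has a $\hat u$–$\hat v$ walk of the same sign in its shadow. Consequently **$G$ has at most $Dp$ disjoint odd cycles.** Otherwise (S) would give $p+1$ disjoint odd closed walks on $\Sigma$. Their intersection matrix would be the identity, contradicting (T6).

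**Lemma 12.** *We can either route $t$ pairs, or find a set $Z_1$ with $|Z_1|\le3b$ and a partial function $\pi:V(G)\to\mathbb Z_2$ such that:*

1. *every path in $G^--Z_1$ from a vertex $v$ to a port has sign $\pi(v)$;*
2. *every demand path in $G-Z_1$, with ends $s$ and $x$, has sign $\pi(s)+\pi(x)$.*

*In particular, $\pi$ is defined at all these vertices.*

*Proof.* Apply (T5) to $G^-$ and $\Omega$.

*Suppose there are $b$ disjoint odd $\Omega$-paths.* Pairwise non-crossing ones close up in the router to disjoint odd cycles. So Lemma 6 gives $2(3t)^3+t(6t+1)$ of them whose ends pairwise cross.

Choose $(3t)^3$ independent demand pairs by Lemma 4, and link their terminals to $\Omega$ by Lemma 11. At least $t(6t+1)$ of the crossing paths remain untouched. Choose $3t$ demand pairs whose port pairs are homogeneous. If they do not cross, the router joins them.

Suppose they cross. Split the untouched paths into $6t+1$ groups of $t$ consecutive paths. For some group, the intervals $A$ and $B$ spanned by its left and right ends contain none of the $6t$ terminal ports.

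Split the $3t$ pairs into three consecutive groups. For one of them, the intervals $U$ and $V$ spanned by its left and right ports are disjoint from $A$ and $B$. At least one of the pairings $\{UA,VB\}$ and $\{UB,VA\}$ is non-crossing. Realize it by two rainbows. Each rainbow reverses the order and the crossing paths preserve it, so all $t$ pairs are joined correctly.

*Suppose instead that a set $Z_0$ of at most $2b$ vertices meets all odd $\Omega$-paths.* In $G^--Z_0$, identify the ports to one vertex $o$. No odd cycle contains $o$. In a 2-connected graph with an odd cycle, every vertex lies on an odd cycle. Hence no block containing $o$ has an odd cycle.

Every odd cycle in the component of $o$ therefore lies in the portion hanging from some cut vertex $v\ne o$ of these blocks. Portions hanging from different cut vertices are disjoint, so at most $Dp$ of them contain odd cycles. Add their cut vertices to $Z_0$ to obtain $Z_1$.

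Now all walks in $G^--Z_1$ from a vertex $v$ to $\Omega$ have the same sign. Call it $\pi(v)$. This gives (1).

A demand path avoiding $Z_1$ lies in $\mathrm{big}(Z_1)$, so by (C) $\pi$ is defined at its ends. Replace its segments inside $C_{Z_1}$ by segments of that cycle. All edges involved have sign 0, and the result is a walk in $G^--Z_1$. This gives (2). ∎

## 7. Spread terminals

**Lemma 13.** *Suppose we are given $3aD$ demand pairs whose sources are distinct and independent, and whose sinks are at distance more than $R$ from each other and from all rims. Then we can route $t$ pairs.*

*Proof.* Each source is within distance $2\mu$ of at most one sink. A graph with an orientation of out-degree at most one is 3-colourable. So we can keep $aD$ pairs $(s_i,x_i)$ such that no source is within distance $2\mu$ of another pair's sink.

**Step 1: many paths from each sink.** Let $A_i$ be an initial segment, of rank exactly $m$, of a demand path starting at $x_i$. (Throughout, pairs that have no demand path are discarded.) By (N), $A_i$ has no vortex vertex and lies within distance $2\mu$ of $x_i$. So the paths $A_i$ are disjoint and lie outside the collar. Put $A=\bigcup A_i$, and let $Z_A$ be a cut for $A$ of size at most $aDm$.

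Let $|Z|<m$, and let $v\in\mathrm{big}(Z)$ be a source or a vertex of some $A_i$. We claim that $v$ reaches $\Omega$ in $G^--Z$ while avoiding $A$ or $A\setminus A_i$, respectively.

Put $Z'=Z\cup Z_A$, so that $|Z'|\le\mu$. Follow a path in $\mathrm{big}(Z)$ from $v$ until it first enters $\mathrm{big}(Z')$. Let $P$ be the part before it enters. Then $\rho(P\cup A)\le\mu$.

- If $v\in A_i$, then (N) shows that $P$ meets no $A_j$ with $j\neq i$.
- If $v=s_i$, the same holds by (N) and our choice of pairs. Also $P$ misses $A_i$, since no demand path has rank at most $\mu$.

Continue inside $\mathrm{big}(Z')$, which avoids $A$, and use (C). This proves the claim.

By Menger's theorem, the sources can be linked to $\Omega$ in $G^--A$. Likewise, each $A_i$ has $m$ disjoint paths to $\Omega$ in $G^-$ that meet $A$ only in their first vertices. Call such paths *spokes*.

The starting sets of families of disjoint spokes are the independent sets of a gammoid, in which each $A_i$ has rank at least $m$. Greedy selection gives $m/(aD)$ spokes for every $i$, all disjoint. Colour them by (S), and take the most frequent colour at each sink. We obtain $a$ sinks, each with $(2a+2p+1)(2q+a+1)$ spokes, such that all these spokes have disjoint shadows.

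**Step 2: parallel spokes.** In the shadow of each spoke, choose a path between its ends, called its *arc*. Contract $\Delta$ and each of the $a$ paths $A_i$ to a point. The arcs form a star with multiple edges, drawn on $\Sigma$.

If it has $e$ edges, Euler's formula gives at least $e-a-p$ disc faces. Their lengths are even and sum to at most $2e$. So at least $e-2(a+p)$ of them have length two.

Thus, with at most $2(a+p)$ exceptions, arcs that are consecutive in the port order bound a disc face of length two. The exceptions split the arcs into at most $2a+2p+1$ runs, each belonging to a single sink. Every sink therefore has $2q+a+1$ consecutive spokes in one run. Call the middle $a+1$ its *stems*, and the others its $q$ left and $q$ right *shields*.

A left and a right shield arc of one sink bound a closed disc, which we call a *strip*. Apart from their ends, the shadows of that sink's stems lie in the interior of the strip. Strips of different sinks meet only at the contracted router.

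Number the sinks $1,\dots,a$ from left to right. Their groups of stems divide the remaining ports into *gaps* $I_0,\dots,I_a$. Here $I_i$ lies after all stems of sink $i$ and before all stems of sink $i+1$. Let $G'$ be $G^--A$ with all stems deleted.

**Step 3: for each $i\ge1$, $G'$ has $q$ disjoint paths from $I_i$ to other gaps.** Let $Z\subseteq V(G')$ with $|Z|<q$. By Menger's theorem it suffices to find one such path avoiding $Z$. For every sink, choose a left and a right shield that miss $Z$, and take the strip they bound.

Let $\mathcal F$ be the smallest set of faces of $\hat H$ that contains all faces incident with $A_i$ and is closed under sharing a vertex of $Z$. Every vertex incident with a face of $\mathcal F$ is within distance $2\mu+2q\le4\mu$ of $x_i$. So none is on a rim, in the collar, or in $A\setminus A_i$.

Let $S$ be the set of edges that have a face of $\mathcal F$ on exactly one side. Every vertex has even degree in $S$. By the definition of $\mathcal F$, no edge of $S$ has an end in $A_i\cup Z$. Hence $S$ lies in $G^--A-Z$ and has no vortex vertex.

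Let $S'$ consist of the edges of $S$ outside all the closed strips. It avoids the stems, so it lies in $G'-Z$. Vertices not on a chosen shield arc have even degree in $S'$.

Walk alongside a chosen shield arc of sink $j$, just outside its strip, from $A_j$ to the router. The walk starts in a face of $\mathcal F$ exactly when $j=i$, and it ends outside $\mathcal F$. It enters or leaves $\mathcal F$ once for each end of an $S'$-edge on the arc. So the sum of the $S'$-degrees on this arc is odd exactly when $j=i$.

The chosen shields ending in $I_i$ are the right shield of $i$ and, if $i<a$, the left shield of $i+1$. Their combined degree sum is odd. Some component of $S'$ contributes an odd amount to this sum. By the handshake lemma, that component also meets a chosen shield arc ending in another gap.

A non-vortex vertex on an arc belongs to the shield itself. So this component and the two shields contain the required path.

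**Step 4: disjoint bundles.** For each $i\ge1$, at least $q/a$ of these paths end in a single gap $I_{j(i)}$. By 3-colouring, choose $k^3$ indices $i$ such that none of their indices $j(i)$ is chosen. Call the chosen gaps *home gaps*.

Greedy selection in the gammoid of paths to non-home gaps gives $q/a^2$ paths from every home gap, all disjoint. For each home gap, keep $q/a^3$ that end in a single gap. Call these paths a *bundle*.

Scan their far ends from left to right. As soon as an unprocessed bundle has $q/a^4=2a$ ends in the current interval, keep just those paths of that bundle and start a new interval. Each other bundle loses fewer than $2a$ ends in that interval, so every bundle is processed.

Each bundle now joins two intervals of ports, its *home block* and its *far block*. All blocks are disjoint, and each lies within a gap.

Link the $a$ sources to $\Omega$ in $G^--A$, applying Lemma 11 to the bundle paths and the stems without their first vertices. Every sink keeps an untouched stem, and every bundle keeps $t$ untouched paths. Retain only these.

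Every terminal of the $a$ pairs now has its own path to a port. These paths are disjoint from each other and from the bundles. Between any two blocks in different gaps there is a sink's port.

**Step 5: routing.** By Lemma 6, choose $k=4t(t+1)$ bundles whose pairs of blocks are homogeneous. We form $t$ groups, each with a *territory* and $t+1$ *jumps*. A jump consists of $t$ disjoint paths between two blocks that have a sink's port between them.

- If the bundles are in series, take groups of $t+1$ consecutive bundles. Each bundle is a jump. The territory is the interval spanned by the group.
- Otherwise all left blocks precede all right blocks. Keep $2t(t+1)$ bundles whose home blocks are on the same side, and take groups of $2t+2$ consecutive bundles. The territory consists of the two intervals spanned by the group's home blocks and far blocks. Pair consecutive bundles and join their far blocks by rainbows. This makes $t+1$ jumps between home blocks.

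In both cases the territories are disjoint, and the jumps of each group are in series.

Suppose every territory contains both ports of some demand pair. Then ignore the jumps and route one pair in each territory. If its two ports lie in the same interval, match them directly. Otherwise match them to the two ends of one bundle path of the group. This matching is non-crossing, so we are done.

Otherwise take a group whose territory does not contain both ports of any pair. Number its jumps $0,\dots,t$ from left to right. For $j\ge1$, choose a sink's port $y_j$ between the blocks of jump $j$. The $t$ corresponding source ports lie outside the territory. Match them without crossings to the left block of jump 0, using a rainbow in the cyclic order of the ports.

The $t$ source paths emerge in the right block of jump 0. Say that they *wait* at these ports. For $j=1,\dots,t$, do the following.

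1. Take the paths waiting to the right of the path destined for $y_j$. Match them by a rainbow into the left block of jump $j$. They now wait in its right block.
2. Match the port of the path destined for $y_j$ to $y_j$.

In a left-to-right scan, push each waiting port onto a stack. Every match above pops the top of the stack, so these matches do not cross.

They all lie in an interval that contains no end of an initial source match. The same is true of the rainbows between far blocks, which lie in a disjoint interval. So the whole matching is non-crossing. Realizing it in the router routes $t$ pairs. ∎

## 8. Clustered terminals

We now complete the proof of Proposition 9. We may assume that Lemma 12 returned $Z_1$ and $\pi$.

### 8.1 Two centres

Choose demand pairs greedily, subject to two conditions. Each new source must be outside the closure of the earlier sources. Each new sink must be at distance more than $R$ from the earlier sinks and from all rims.

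If we obtain $3aD$ pairs, Lemma 13 applies. Otherwise, by Lemma 3, all but at most $3aD$ of the remaining optimal pairs have their sink within distance $R+2$ of one of at most $3aD+p$ vertices. These are the chosen sinks and one vertex of each rim.

Repeat with sources and sinks exchanged. If both attempts fail, the choice of $K$ gives vertices $c,c'$ of $T$ and $3b+2D'L^3$ optimal pairs $(s,x)$ with
$$\mathrm{dist}(s,c)\le R+2,\qquad \mathrm{dist}(x,c')\le R+2.$$
The algorithm tries all $c,c'$ outside the collar.

If $c\neq c'$, add an edge $cc'$ to $T$ over a new handle and extend $\lambda$ to it. The Euler genus is now at most $p+2$. Build a spanning tree by combining spanning trees of the parts with a breadth-first tree of the contracted graph, rooted at the part of $c$.

For a pair $e=(s,x)$, let $\alpha_e$ be the tree path from $\hat s$ to $\hat x$. Call $e$ **short** if:

- $\alpha_e$ avoids the collar;
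- the content of $\alpha_e$ has rank at most $\omega$;
- $\pi(s)$ and $\pi(x)$ are defined.

For a short pair, put
$$\sigma(e)=\lambda(\alpha_e)+\pi(s)+\pi(x).$$

For each of the optimal pairs above, $\alpha_e$ uses at most $2R+7$ parts. All of them are within distance $2R+5\le3R$ of $s$ or $x$. So at least $2D'L^3$ optimal pairs are short and have paths avoiding $Z_1$.

A thin neighbourhood of the spanning tree is a disc. For each terminal $z$, mark a distinct point on its boundary, next to $\hat z$ and off all edges. Cut the boundary at one further point. This gives a linear order on the terminals, the *tree order*.

### 8.2 The intersection matrix

We consider families of short pairs equipped with disjoint paths that avoid $Z_1$. There are two kinds.

- In a *routed* family, each pair has a demand path.
- In a *linked* family, each pair has two paths in $G^-$ from its terminals to ports.

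All these paths have rank at least $N$. Call the family *clean* if, for all distinct $e$ and $f$, the shadows of the paths of $f$ avoid both $\alpha_e$ and the shadows of the paths of $e$.

By (S) and Lemma 3, any $r$ members have at most $(2D+\omega)r$ conflicts among them. So the conflict graph is $D'$-colourable, and **every family has a clean subfamily containing at least a $1/D'$ fraction of its members.**

For $e=(s,x)$ in a clean family, let $\beta_e$ be the walk from $\hat s$ to $\hat x$ that follows its path or paths through their shadows. In the linked case, join the two ports by a path inside $\Delta$. Let $\gamma_e=\alpha_e+\beta_e$.

Write $\tau_{ef}=1$ if $e$ and $f$ cross in the tree order, and $\tau_{ef}=0$ otherwise. Write $\xi_{ef}=1$ if the family is linked and their port pairs cross, and $\xi_{ef}=0$ otherwise.

**Lemma 14.** *In a clean family,*
$$\langle\gamma_e,\gamma_e\rangle=\sigma(e),\qquad \langle\gamma_e,\gamma_f\rangle=\tau_{ef}+\xi_{ef}\quad(e\ne f).$$

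*Proof.* Lemma 12 gives $\lambda(\beta_e)=\pi(s)+\pi(x)$. This proves the first identity.

For each $e=(s,x)$, temporarily add an edge $\bar e$ from $\hat s$ to $\hat x$. It leaves the neighbourhood of the tree at the marked points and runs over its own new handle. This does not change the products of existing closed walks. Write
$$\gamma_e=(\alpha_e+\bar e)+(\beta_e+\bar e)$$
and expand the product for $e\ne f$. By (T6) and cleanness:

- $\langle\alpha_e+\bar e,\alpha_f+\bar f\rangle=\tau_{ef}$, since these curves are disjoint outside the neighbourhood of the tree;
- both mixed terms vanish, since the curves involved are disjoint;
- $\langle\beta_e+\bar e,\beta_f+\bar f\rangle=\xi_{ef}$, since these curves are disjoint in the routed case and disjoint outside $\Delta$ in the linked case. ∎

The walks $\gamma_e$ lie on the surface of Euler genus at most $p+2$, so their intersection matrix has rank at most $p+2$. Over $\mathbb Z_2$, the $r\times r$ identity plus a constant matrix has rank at least $r-1$. Hence:

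**(M)** Suppose a clean family has at least $p+4$ members, and its intersection matrix has a constant diagonal and constant off-diagonal entries. Then the two constants are equal.

### 8.3 A pattern in the optimum

Call a family of short pairs **balanced** if it is homogeneous in the tree order and one of the following holds:

- it is crossing, and all its pairs have $\sigma=1$;
- it is nested or in series, and all its pairs have $\sigma=0$.

Start from the $2D'L^3$ short optimal pairs. Pass to a clean subfamily, then to one with constant $\sigma$, and then apply Lemma 6. This leaves $L$ optimal pairs that are homogeneous in the tree order. By Lemma 14 and (M), they form a balanced family.

### 8.4 Finding an independent balanced family

Balanced families are exactly the chains in the following polynomially many partial orders on short pairs.

- On pairs with $\sigma=0$: lying entirely to the left.
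- On pairs with $\sigma=0$: being strictly nested inside.
- For each position between consecutive terminals, on pairs with $\sigma=1$ that straddle it: having both ends strictly to the left of the corresponding ends.

The algorithm tries every such order $\prec$. Let $\mathcal L_1$ be its ground set. Put $e\in\mathcal L_{j+1}$ if greedy selection finds $2\nu$ independent pairs in $\{f\in\mathcal L_j:f\prec e\}$.

For one of the orders, $L=4\nu^2$ optimal pairs form a chain. By Lemma 4 and induction, all but the first $4\nu(j-1)$ members of this chain lie in $\mathcal L_j$. So $\mathcal L_\nu\ne\emptyset$.

Choose $e_\nu\in\mathcal L_\nu$. Its two terminals are independent, by Lemma 4 with $J=\emptyset$.

Suppose we have chosen independent pairs $e_\nu\succ\dots\succ e_{j+1}$ with $e_{j+1}\in\mathcal L_{j+1}$. Let $J$ be their terminal set, so that $|J|<2\nu$. Consider the $2\nu$ independent pairs that witness $e_{j+1}\in\mathcal L_{j+1}$. At most $|J|$ of their terminals lie in $\mathrm{cl}(J)$, so one of these pairs has neither terminal there. By Lemma 4 we can take it as $e_j$.

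This produces an independent balanced family of $\nu$ pairs.

### 8.5 Routing the family

Link its $2\nu$ terminals to $\Omega$ in $G^-$. Discard the at most $3b$ pairs whose paths meet $Z_1$. Pass to a clean subfamily of size $(t+p+5)^3$. By Lemma 6, choose $t+p+5$ of its members whose port pairs are homogeneous.

Because the family is balanced, $\tau_{ef}=\sigma(e)$ is one constant for all $e\neq f$. If the port pairs were crossing, Lemma 14 would give this constant on the diagonal and its complement off the diagonal. That contradicts (M).

So the port pairs are non-crossing, and the router joins them. Every step takes polynomial time. This proves Proposition 9, and with it Theorem 1. ∎

## 9. The approximation ratios

*Proof of Theorem 2(a).* Consider the greedy algorithm that repeatedly routes a shortest demand path [19]. While at least $\mathrm{OPT}/2$ optimal paths are untouched, the chosen path has at most $2n/\mathrm{OPT}$ vertices, so it touches at most that many optimal paths. Greedy therefore routes at least $\mathrm{OPT}^2/(4n)$ pairs.

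The better of this solution and that of Theorem 1 has ratio
$$O\big(\min\{\mathrm{OPT}^{1-\delta},\,n/\mathrm{OPT}\}\big)=O\big(n^{(1-\delta)/(2-\delta)}\big).$$
The exponent is below $1/2$. ∎

For EDP, attach a private pendant edge for each occurrence of a terminal and pass to the line graph. Theorem 1 then routes $\Omega(\mathrm{OPT}^\delta)$ pairs. To bound the ratio by the number of vertices, we need a replacement for the greedy bound. We use random walks and the local lemma, a method familiar from routing in expanders [1].

**Lemma 15.** *For EDP, one can route $\min\{\mathrm{OPT},\mathrm{OPT}^2/n\}/\mathrm{polylog}\,n$ pairs in expectation, in expected polynomial time.*

*Proof.* Put $\phi=1/(8\log_2n)$, $\ell=C\log^3n$, $\eta=1/(100\ell^2)$ and $d=C\eta^{-1}\log n$, for a large constant $C$.

*Decomposition.* We partition the edges into a set $E_0$ of size $O(nd\log n)$ and edge-disjoint *expanders*, each with minimum degree at least $d$ and spectral gap at least $\phi^2/2$.

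In one round, repeat the following operations while possible. Delete a vertex of degree below $d$, and put its edges in $E_0$. If a component has smaller spectral gap, use Cheeger's inequality to find a cut of conductance at most $\phi$, and defer the cut edges to the next round.

Charge each cut to its side of smaller volume. This shows that at most half the edges are deferred, so $O(\log n)$ rounds suffice.

*Routing in an expander.* Suppose each vertex $u$ is an end of at most $\eta\deg(u)$ requests. We show that all requests can be routed edge-disjointly.

For a request $uv$, sample a lazy random walk of length $2\ell$ from $u$, conditioned on ending at $v$. After $\ell$ steps, all transition probabilities are between $1/2$ and $3/2$ times the stationary ones. So conditioning multiplies the probability of an event in the first half by at most 3. By reversibility the same holds for the second half, viewed from $v$.

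By stationarity, the expected number of walks using any given edge is at most $6\eta\ell$. For one request, the probabilities of sharing an edge with each other request thus sum to at most $12\eta\ell^2<1/8$. The algorithmic local lemma [22] finds edge-disjoint walks.

*Rounding.* Take a maximum fractional routing, of value $F\ge\mathrm{OPT}$. Put $h=\max\{1,2|E_0|/F\}$. Discard the flow paths with more than $h$ edges of $E_0$. This loses at most $F/2$.

Independently for each demand, select at most one path, choosing each path with probability $\eta/(10h)$ times its flow. Drop selected paths that share an edge of $E_0$. Treat every expander edge on a remaining path as a request in that expander.

Condition on a given path being selected. It is dropped with probability at most $\eta/10$. A simple path creates at most two requests at a vertex. So by Chernoff's bound, all the bounds $\eta\deg(u)$ hold with probability $1-o(1)$. When they hold, we route all requests edge-disjointly.

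The expected number of routed pairs is $\Omega(\eta F/h)$, as required. ∎

*Proof of Theorem 2(b).* The better of the two algorithms has ratio
$$\tilde O\big(\min\{\mathrm{OPT}^{1-\delta},\,1+n/\mathrm{OPT}\}\big)=\tilde O\big(n^{(1-\delta)/(2-\delta)}\big).$$
Repetition makes the guarantee hold with high probability. ∎

*Proof of Theorem 2(c).* Compute a rooted binary tree decomposition with bags of size at most $\tau=O(\mathrm{tw}\sqrt{\log\mathrm{tw}})$ [11]. Choose $t=\Omega(\tau^\delta)$ so that we can route $t$ pairs whenever the optimum is at least $\tau$.

Let $G_u$ be induced by the bags at and below a node $u$. While the algorithm succeeds at the root, find a node $u$ such that it succeeds on $G_u$ but on neither child's graph. Keep these $t$ paths and delete $V(G_u)$.

An optimal path meeting $G_u$ either meets the bag of $u$ or lies in a child's graph. So each round destroys at most $3\tau$ optimal paths, and fewer than $\tau$ remain at the end.

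If at least one round occurs, the ratio is $O(\tau/t)$. Otherwise $\mathrm{OPT}<\tau$, and Theorem 1 applies directly. In both cases the ratio is $O(\tau^{1-\delta})$. ∎
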